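\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathcal G}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Hom}{\operatorname{Hom}}

\title{Rho invariants and geodesic flows of spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C22, 57R67 (primary), 53D25, 57S25 (secondary)}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a homotopy sphere of odd dimension at least five all of whose geodesics are closed, and $G$ a group of odd order acting freely on $\Sigma$ by isometries. We recover the square of the $\rho$-invariant of the action from the geodesic flow. We deduce that a closed Riemannian manifold whose geodesic flow is topologically orbit equivalent to that of a spherical space form is homeomorphic to that space form. We also show that no fake lens space in a generic linear simple homotopy type of prime order has a metric with all geodesics closed.
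\end{abstract}

\maketitle

\section{Introduction}

The conjugacy problem asks how much of a closed Riemannian manifold $M$ can be read off from the geodesic flow on its unit tangent bundle $SM$; see \cite{BM} for a survey.

In nonpositive curvature the flow often determines the metric. This was proved by Otal \cite{Otal} and Croke \cite{Croke} for surfaces, by Croke and Kleiner \cite{CK} for flat tori, and by Besson, Courtois and Gallot \cite{BCG} for hyperbolic manifolds, under various regularity assumptions on the conjugacy. In constant positive curvature it does not: Weinstein observed that Zoll metrics on $S^2$ have the same flow as the round metric. The natural problem there is to recover the manifold.

A manifold with the flow of a spherical space form is a \emph{Besse manifold}, which means that all its geodesics are closed. By the Bott--Samelson theorem \cite[Ch.~7]{Besse} an odd dimensional Besse manifold is a quotient $\Sigma/G$ of a homotopy sphere. Radeschi and Wilking \cite{RW} proved that in dimensions above three the prime geodesics of $\Sigma$ have a common length, and Lin and Schmidt \cite{LS} deduced that Besse metrics on real projective spaces of these dimensions are round. Groups of odd order contain no antipodal map, and this approach does not apply to them. Moreover, in dimensions at least five, a space form with nontrivial group of odd order is simple homotopy equivalent to infinitely many pairwise non-homeomorphic smooth manifolds. These fake space forms are told apart by the $\rho$-invariant of Atiyah and Singer \cite{AS,Wall}.

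Does the geodesic flow of a spherical space form determine the manifold? Can a fake lens space be a Besse manifold at all? We settle the first question, up to homeomorphism, in every dimension and for every group (Theorem \ref{space forms}). The second we settle only for generic weights of prime order, where the answer is no (Theorem \ref{lens}).

The difficulty is that the $\rho$-invariant of $SM$ is zero, so that the invariant we need is lost on passing to the unit tangent bundle. We find its square one step further on. The flow is a free circle action on $Y=S\Sigma$, and the manifold $Z=(Y\times S^3)/S^1$ depends only on this action. Our main theorem (Theorem \ref{main}) says that
$$\rho(g,Z)=\pm\, 2\,\rho(g,\Sigma)^2+e,\qquad e\in\{-1,0,1\},$$
for all $g\neq 1$ in $G$. The left hand side is a topological invariant of the flow, and the $G$-signature theorem computes it from the $g$-invariant geodesics.

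The proof compares the space of geodesic segments of length at most one period with two copies of $\Sigma\times\Sigma$. The tool is the difference of the energies of two paths with the same end points. Difference functions, and the duality given by exchanging their two variables, are familiar from generating family homology \cite{Traynor,ST}; here they provide algebraic surgeries in the sense of Ranicki \cite{Ranicki}. The closest earlier results concern exact Lagrangians in cotangent bundles, whose Whitehead torsion \cite{AK} and normal invariant \cite{AACK,PS} are known to be constrained. Those results do not address the $L$-group obstruction (compare \cite{AG}), and a homeomorphism of unit tangent bundles does not produce such a Lagrangian.

We proceed as follows. In section \ref{section rho} we replace $Z$ by a manifold $K$ which maps to the join $\Sigma*\Sigma$. In section \ref{section paths} we study spaces of short paths, and in section \ref{section surgery} we perform the surgeries. In section \ref{section formula} we extend the resulting cobordism over the join and prove the main theorem. Section \ref{section applications} contains the applications. An appendix collects what we need about Poincar\'e complexes of sheaves.

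\section{The $\rho$-invariant and the manifold of geodesics}\label{section rho}

In this section we fix the notation and introduce the manifolds to be compared.

Until the end of section \ref{section formula}, $\Sigma$ is a Riemannian homotopy sphere of dimension $n=2m-1\geq5$ whose geodesics are all closed with least period $2\pi$, and $G$ is a group of odd order acting freely by isometries. By \cite{Besse,RW}, every Besse $n$-manifold with fundamental group of odd order is such a quotient $\Sigma/G$, up to scaling. We often use that $G$ acts trivially on any real representation of dimension one. Homology has real coefficients unless stated otherwise.

Let $\pi:T\Sigma\to\Sigma$ be the projection and $\phi_t$ the geodesic flow on $Y=S\Sigma$. The manifold of geodesics $\GG=Y/S^1$ is symplectic, and its symplectic form represents a fixed multiple of the Euler class of $Y\to\GG$. Since $Y$ has the integral cohomology of $S^{n-1}\times S^n$, the Gysin sequence and Poincar\'e duality give
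\begin{equation}\label{cohomology G}
H^j(\GG;\Z)=\begin{cases}\Z^2& j=n-1,\\ \Z& j\text{ even},\ 0\leq j\leq 2n-2,\ j\neq n-1,\\ 0&\text{otherwise,}\end{cases}
\end{equation}
with trivial $G$-action. We orient $Z=(Y\times S^3)/S^1$ as the boundary of the complex disc bundle $(Y\times D^4)/S^1$ over $\GG$.

\subsection{The $\rho$-invariant}
Let $N$ be a closed oriented free $G$-manifold of odd dimension. Some multiple $kN$ bounds a compact oriented free $G$-manifold $B$, and one sets
$$\rho(g,N)=\tfrac1k\Sign(g,B),\qquad g\neq1.$$
This number is invariant under equivariant orientation preserving homeomorphisms \cite[\S14B]{Wall}. Put $\OO=\Z_{(2)}[e^{2\pi i/|G|}]$.

\begin{lemma}\label{parity}
We have $\rho(g,\Sigma)\in1+2\OO$.
\end{lemma}
\begin{proof}
We may assume $G=\langle g\rangle$. The manifold $\Sigma/G$ is a mod $2$ homology sphere of odd dimension, so it is an oriented boundary. The reduced bordism group of $BG$ has odd order, hence $k\Sigma=\partial B$ with $k$ odd.

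Let $\chi_i$ be the trace of $g$ on $H_i(B)$. The trace on $H_i(B,\partial B)$ is $\chi_{2m-i}$. The sequence of the pair gives $\chi_i=\chi_{2m-i}$ for $2\leq i<m$, and $\chi_0+\chi_1+\chi_{2m-1}+\chi_{2m}\equiv k$ modulo $2\OO$. The Lefschetz number of $g$ vanishes, so $\chi_m\equiv k$. Finally, $\Sign(g,B)$ is the difference of two characters whose sum is $\chi_m$.
\end{proof}

Write $X=\Sigma\times\Sigma$, with the diagonal action and with projections $p_1,p_2$. The join $J=\Sigma*\Sigma$ is the double mapping cylinder of $p_1$ and $p_2$. It is a topological sphere of dimension $2n+1$.

\begin{lemma}\label{join}
We have $\rho(g,J)=\pm\rho(g,\Sigma)^2$, with a sign depending only on $n$.
\end{lemma}
\begin{proof}
Let $\partial B=k\Sigma$, and let $B^+$ be obtained by coning off each boundary component. The action on $B^+\times B^+$ is free away from $k^2$ fixed points, each with link $J$. Remove conical neighbourhoods of these points and use the multiplicativity of the $G$-signature.
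\end{proof}

\subsection{The manifold $K$}
Let $\mathbb D$ be the unit disc bundle of $T\Sigma\oplus\R$ and put $\overline\Gamma=\partial\mathbb D$. For $v\in Y$ and $0\leq t\leq2\pi$, write $(v,t)$ for the point $(\sin(t/2)\,v,\cos(t/2))$ of $\overline\Gamma$. The formula
$$r(v,t)=(\phi_tv,t)$$
defines a diffeomorphism of $\overline\Gamma$. Indeed, near $t=0$ and $t=2\pi$ it is the time $\pm1$ map of the geodesic flow on $T\Sigma$. We define
$$K=\mathbb D\cup_r\mathbb D,\qquad E:\overline\Gamma\to X,\quad E(v,t)=(\pi v,\pi\phi_tv).$$
The maps $p_1E$ and $p_2E$ are the restrictions of the bundle projections of the two halves of $K$. Inserting a collar $\overline\Gamma\times[0,1]$ between the halves, we obtain a $G$-map
$$\widehat E:K\to J$$
which is $E\times\mathrm{id}$ on the collar.

\begin{lemma}\label{K and Z}
We have $\rho(g,K)=\rho(g,Z)$.
\end{lemma}
\begin{proof}
The space $\mathbb D$ is the product of $Y$ with a half disc, in which $Y$ is collapsed to $\Sigma$ over the diameter. Gluing two such products along the arcs by $r$ gives a $Y$-bundle $\mathcal Y$ over a disc. Its boundary is $Y\times S^1$, because $\phi_0=\phi_{2\pi}=\mathrm{id}$. If $D\Sigma$ denotes the tangent disc bundle, then
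$$K\cong\mathcal Y\cup(D\Sigma\times S^1),\qquad Z\cong\mathcal Y\cup(Y\times D^2),$$
the latter being the bundle over $S^2$ with clutching loop $\phi_t$. We orient $K$ and $Z$ compatibly on $\mathcal Y$.

Attaching $D\Sigma\times D^2$ to $Z\times[0,1]$ along $Y\times D^2$ gives a free $G$-cobordism $B$ from $Z$ to $K$. Since $H_{n+1}(B,Z)=H_{n+1}(D\Sigma,Y)=0$, the middle homology of $B$ comes from its boundary. Hence $\Sign(g,B)=0$.
\end{proof}

\section{Short paths on $\Sigma$}\label{section paths}

In this section we compute the homology of the spaces of paths slightly shorter than a closed geodesic.

\begin{lemma}\label{index}
A geodesic segment of length $2\pi$ has $n-1$ interior conjugate points, counted with multiplicity.
\end{lemma}
\begin{proof}
The closed geodesics of length $2\pi j$ form a nondegenerate critical manifold $Y$ in the free loop space $\LL\Sigma$. Their Poincar\'e map is the identity, so their index $\lambda_j$ is the number of interior conjugate points \cite[\S1]{BTZ}. Thus $\lambda_j=j\lambda_1+(j-1)(n-1)$, which is at least $\lambda_1+2$ for $j>1$. The first nonzero group $H_*(\LL\Sigma,\Sigma;\Z/2)$ therefore lies in degree $\lambda_1$. For a homotopy sphere this degree is $n-1$.
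\end{proof}

Fix a positive $\varepsilon$ below the injectivity radius, and put $\ell=2\pi-\varepsilon$ and $c=\ell^2$. For a large odd integer $s$, let $\mathcal P\subset\Sigma^{s+1}$ be the manifold of broken geodesics $(x_0,\dots,x_s)$ with energy
$$f=s\sum_i d(x_{i-1},x_i)^2<c+1,$$
as in \cite[\S16]{MilnorMorse}. The end point map $q:\mathcal P\to X$ is a submersion with oriented fibres of even dimension $k=(s-1)n$. Put $P=\{f\leq c\}$, which is compact, and $P^\circ=\{f<c\}$. Write $P_b$ and $P^\circ_b$ for their fibres over $b\in X$.

The fibre derivative of $f$ vanishes transversally, exactly on the unbroken geodesics. At a geodesic $\gamma:[0,1]\to\Sigma$ we have
\begin{equation}\label{first variation}
df=2\,q^*\big(-\dot\gamma(0),\dot\gamma(1)\big).
\end{equation}
The geodesics in $P$ form the manifold $\Gamma=\{t\leq\ell\}\subset\overline\Gamma$, and $q=E$ on $\Gamma$. The remaining cap $\{t\geq\ell\}$ is mapped by $E$ diffeomorphically onto $T=\{(x,y):d(x,y)\leq\varepsilon\}$. So we write
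$$\overline\Gamma=\Gamma\cup T,\qquad S=\partial T\cong\partial\Gamma,\qquad U=X\setminus T.$$

\begin{lemma}\label{fibres}
The complexes $q_*\R_P$ and $q_!\R_{P^\circ}$ are locally constant on each of $\Int T$, $S$ and $U$. The fibres have the homology of the following spaces:
$$\begin{array}{c|ccc} &\Int T&S&U\\ \hline P_b&\mathrm{point}&S^{n-1}&S^{n-1}\\ P^\circ_b&\mathrm{point}&\mathrm{point}&S^{n-1}\end{array}$$
If $\overline\Gamma$ is oriented so that $E$ preserves orientation near $t=0$, then $E$ has degree $2$.
\end{lemma}
\begin{proof}
The value $c$ is critical in the fibre over $b$ only when $b\in S$. There is then one critical point at level $c$, which is nondegenerate of index $n-1$ by Lemma \ref{index}. The Morse lemma with parameters gives local triviality over the three sets. It also shows that crossing $S$ from $T$ to $U$ attaches one $(n-1)$-cell, which for $b\in S$ is present in $P_b$ and absent from $P_b^\circ$.

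Let $b\in U$ be a pair of non-conjugate points. The geodesics in $P_b$ have index at most $n-1$. All other geodesics with these end points are longer than $2\pi$, and so have index at least $2n-2$. Comparing with $\Omega\Sigma$, we see that $P_b$ has the homology of $S^{n-1}$, and that its fundamental class is a generator $u$ of $H_{n-1}(\Omega\Sigma)$. The Jacobian of $E$ at a geodesic has sign $(-1)^{\ind}$, so $\deg E=\chi(P_b)=2$.

Now let $b$ lie on the diagonal. Then $P_b$ consists of loops of energy less than $4\pi^2$, and the space of all such free loops retracts onto $\Sigma$. As $u\neq0$ in $H_{n-1}(\LL\Sigma)$, the class $u$ does not come from $P_b$. Hence $H_{n-1}(P_b)=0$. Since $P_b\cup e^{n-1}$ is a homology $(n-1)$-sphere, $P_b$ is acyclic.
\end{proof}

\subsection{Reduction to subanalytic data}
In order to use constructible sheaves, we replace the metric by a $C^\infty$-close real analytic invariant metric, keeping $\ell$ and $s$. Its geodesics need not be closed, but we shall only use properties which are stable under small perturbations.

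The map $E:\Gamma\to X$ is still a local diffeomorphism along $\partial\Gamma$. It still embeds $\partial\Gamma$ as the boundary of a neighbourhood $T$ of the diagonal, on which $p_1$ and $p_2$ are disc bundles. Formula \eqref{first variation} and Lemma \ref{fibres} persist. After an equivariant identification, the new map $E:\overline\Gamma=\Gamma\cup T\to X$ is $C^1$-close to the old one. So $p_1E$ and $p_2E$ again extend to equivariant disc bundle projections on the two halves of the same manifold $K$, and by approximation we take these to be subanalytic of class $C^1$. From now on $f$, $q$, $E$ and $\widehat E$ are subanalytic.

\section{Algebraic surgery on pairs of paths}\label{section surgery}

This section is devoted to the following statement, whose terminology is explained in the appendix. Constant sheaves on oriented manifolds carry their orientation forms.

\begin{proposition}\label{cobordism}
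There is a cobordism $W$ on $X$ between the $2n$-dimensional Poincar\'e complexes
$$F_0=E_*\R_{\overline\Gamma}\qquad\text{and}\qquad F_1=\R_X\oplus\R_X$$
such that $\Phi=\fib(W\to F_1)$ satisfies $p_{i*}\Phi\cong\R_\Sigma[-1]$ for $i=1,2$.
\end{proposition}

We shall construct one Poincar\'e complex $\EE$ and obtain both $F_0$ and $F_1$ from it by surgery.

\subsection{The difference function}
The manifold $\mathcal Q=\mathcal P\times_X\mathcal P$ has dimension $2n+2k$ and contains the compact set $Q=P\times_XP$. Let $f_1,f_2$ be the energies of the two paths, put $\delta=(f_1-f_2)/2$, and let $\iota$ exchange the two paths. We embed $\Gamma$ diagonally in $Q$.

A relation $df_2=\lambda\,df_1$ with $\lambda\neq0$ forces both paths to be geodesics. If $\lambda=1$, they coincide by \eqref{first variation}. If $f_1=f_2=c$, they coincide because $E$ is injective on $\partial\Gamma$. Also $c$ is a regular value of each $f_i$. This proves the first two of the following assertions.
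\begin{enumerate}
\item[(a)] The function $\delta$ has no critical point in $Q\setminus\Gamma$.
\item[(b)] The forms $df_1$ and $df_2$ are independent on $\{f_1=f_2=c\}\setminus\partial\Gamma$.
\item[(c)] Near a point of $\Gamma$ there are coordinates $(y,\sigma,u,w)\in\R^{2n-1}\times\R\times\R^k\times\R^k$ with $\delta=|u|^2-|w|^2$. Near a point of $\partial\Gamma$ we may also assume that $f_1=c+\sigma+\delta$ and $f_2=c+\sigma-\delta$.
\end{enumerate}
To see (c), write the fibre coordinates of the two paths as $\xi\pm\eta$. Then $\delta=\langle\partial_\xi f,\eta\rangle+O(|\eta|^3)$, and $\partial_\xi f$ vanishes transversally. So $\delta$ is Morse--Bott of index $k$ along $\Gamma$. Near $\partial\Gamma$ we apply the Morse--Bott lemma with $\sigma=(f_1+f_2)/2-c$ as a parameter.

\subsection{The complex $\EE$}
We use the duality twisted by $\iota$. Let
$$\Ss=\R_{\{f_1\leq c,\ f_2<c\}}[k].$$
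Then $\Ss\otimes\iota^*\Ss=\R_{\{f_1<c,\ f_2<c\}}[2k]$ maps to $\R_{\mathcal Q}[2k]=\omega_{\mathcal Q}[-2n]$. This map is symmetric because $k$ is even, so it is a form of dimension $2n$.

On a product of half-lines, duality exchanges open and closed walls. So by (b) the map $\Ss\to\Ss^\vee$ is an isomorphism away from $\partial\Gamma$. At a point of $\partial\Gamma$ the stalk of $\Ss$ is zero, and the $j$-th cohomology of the stalk of $\Ss^\vee$ is dual to
$$H_c^{2n+k-j}\big(\{\sigma<-\delta,\ \sigma\leq\delta\}\big).$$
The part of this set where $\delta<0$ is fibred in closed half-lines and contributes nothing. The rest is homeomorphic to $\R^{2n}\times\{|u|\geq|w|\}$, whose compactly supported cohomology is $\R$ in degree $2n+k$. Hence $\partial\Ss$ is a local system of rank one on $\partial\Gamma$, placed in degree zero. It is constant, since $\partial\Gamma\cong Y$ is simply connected.

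A Poincar\'e form on $\R_{\partial\Gamma}$ is unique up to a nonzero scalar. After rescaling the form on $\Ss$, we can therefore glue $\Ss$ to $\R_{\Int T}$ by (A2). We obtain a Poincar\'e complex $\EE'$ on $Q\cup_{\partial\Gamma}T$, where $\iota$ acts trivially on $T$, and a fibre sequence
\begin{equation}\label{E}
\Ss\to\EE'\to\R_T .
\end{equation}
Let $\EE$ be the direct image of $\EE'$ on $X$.

\subsection{The first surgery}
Let $D=\R_{\{f_2<f_1\leq c\}}[k]$. It maps to $\Ss$, and $D\otimes\iota^*D=0$. So we can do surgery on $D\to\EE'$. Let $D_1$ be the direct image of $D$ on $X$.

\begin{lemma}\label{first surgery}
The result of surgery on $D\to\EE'$ is $\R_{\overline\Gamma}$. Hence surgery on $D_1\to\EE$ gives $F_0$.
\end{lemma}
\begin{proof}
We compute the fibre of $\Ss/D\to D^\vee$. Away from $\Gamma$, both complexes equal $\R_{\{f_1\leq f_2<c\}}[k]$ by (a) and (b), and the map is an isomorphism. At an interior point of $\Gamma$, the map on stalks is the shift by $k$ of the restriction from a ball to $\{\delta<0\}\simeq S^{k-1}$. Its fibre is $\R$ in degree zero. At a point of $\partial\Gamma$ both stalks vanish, the second because $\{\delta<0,\ \sigma\leq\delta\}$ is fibred in closed half-lines.

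By \eqref{E}, the result of the surgery is thus a sheaf on $\overline\Gamma$ with stalks of rank one. It is locally constant on $\Int\Gamma$ and on $T$, and it is Poincar\'e. By Lemma \ref{hypersurface} it is locally constant, hence constant. Its form is the orientation form on $T$, and therefore everywhere.
\end{proof}

\begin{lemma}\label{acyclic}
We have $p_{i*}D_1=0$ and $p_{i*}D_1^\vee=0$ for $i=1,2$.
\end{lemma}
\begin{proof}
By duality and by reversal of paths, it suffices to treat $p_{1*}D_1$. Let $\mathcal Q_x$ be the manifold of pairs of paths starting at $x$, and put $B=\mathcal Q_x\cap\{f_2\leq f_1\leq c\}$. We must show that $H^*(B,B\cap\{\delta=0\})=0$.

At a point of $B$ with $\delta>0$, the form $df_1$ is nonzero on $\mathcal Q_x$. Suppose that $d\delta=-\mu\,df_1$ on $\mathcal Q_x$ at this point, with $\mu\geq0$. Then both paths are geodesics, and $\dot\gamma_2(1)=(1+2\mu)\dot\gamma_1(1)$ by \eqref{first variation}. This contradicts $f_2<f_1$. So some tangent vector decreases both $\delta$ and $f_1$, and a partition of unity gives a vector field with this property on $B\cap\{\delta>0\}$.

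Its flow retracts $B$ onto $B\cap\{\delta\leq\eta\}$ for each $\eta>0$. We conclude by letting $\eta\to0$, using the continuity of cohomology on compact sets.
\end{proof}

\subsection{The second surgery}
By the K\"unneth formula, the direct image of $\Ss$ on $X$ has stalks $H^*(P_b)\otimes H_{-*}(P^\circ_b)$. By Lemma \ref{fibres} and \eqref{E}, the cohomology sheaves of $\EE$ are locally constant on the three strata. The nonzero ones have the following ranks:
$$\begin{array}{c|ccc} &\Int T&S&U\\ \hline \mathcal H^{1-n}&0&0&1\\ \mathcal H^{0}&2&2&2\\ \mathcal H^{n-1}&0&1&1\end{array}$$
As $U\simeq\Sigma$ is simply connected, $D_2=\tau_{<0}\EE$ is isomorphic to $\R_U[n-1]$. The complex $\Hom(D_2\otimes D_2,\R_X)$ has cohomology only in positive degrees. So we can do surgery on $D_2\to\EE$.

\begin{lemma}\label{second surgery}
The result of surgery on $D_2\to\EE$ is $F_1$.
\end{lemma}
\begin{proof}
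Call the result $F$. Since $D_2^\vee=\R_{\overline U}[1-n]$, the cohomology of $F$ lies in degrees $0$, $n-1$ and $n$. It is locally constant on the hypersurface $S$ and on its complement, so $F^\vee$ has no cohomology in degrees above $1$. As $F\cong F^\vee$, we get $F=\mathcal H^0\EE$.

By Lemma \ref{first surgery}, $F$ is cobordant to $F_0$. On a dense open set the cobordism is locally constant. There the stalks of $F$ and $F_0$ have the same signature, namely $\deg E=2$. So the form on $F$ is positive definite away from $S$, and $F$ is locally constant by Lemma \ref{hypersurface}. Since $X$ is simply connected, $F$ is given by a representation of $G$ of dimension two. Over $U$ it is the sum of the lines $H^0\otimes H_0$ and $H^{n-1}\otimes H_{n-1}$, so the representation is trivial.
\end{proof}

\subsection{Proof of Proposition \ref{cobordism}}
Composing the traces of the two surgeries gives the cobordism
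$$W=\fib(\EE\to D_1^\vee\oplus D_2^\vee)$$
between $F_0$ and $F_1$. There is a fibre sequence $D_1^\vee[-1]\to\Phi\to D_2$, so $p_{i*}\Phi\cong p_{i*}\R_U[n-1]$ by Lemma \ref{acyclic}. The fibres of $p_i:U\to\Sigma$ are complements of closed discs in $\Sigma$. Hence $p_{i*}\R_U=\R_\Sigma[-n]$, and the proposition follows. \qed

\section{The formula for $\rho(g,\Sigma)^2$}\label{section formula}

We now extend $W$ over the join, using Deligne's truncation from intersection cohomology \cite{GM}.

Let $j:X\times(0,1)\to J$ be the open inclusion and $i:\Sigma\sqcup\Sigma\to J$ the inclusion of the two ends. Call a complex $F$ on $X$ \emph{admissible} if $p_{1*}F$ and $p_{2*}F$ are locally constant. We write $p_*F$ for this pair of complexes on $\Sigma\sqcup\Sigma$, and $F^\circ$ for the pullback of $F$ to $X\times(0,1)$. Then $i^*j_*F^\circ=p_*F$, and we define
$$\widehat F=\fib\big(j_*F^\circ\to i_*\tau_{\geq m}\,p_*F\big).$$
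Thus $i^*\widehat F=\tau_{<m}\,p_*F$ and $i^!\widehat F=(\tau_{\geq m}\,p_*F)[-1]$. The complex $\widehat F$ is the unique extension of $F^\circ$ with $i^*\widehat F$ in degrees $<m$ and $i^!\widehat F$ in degrees $>m$.

\begin{lemma}\label{extension}
If $F$ is admissible and Poincar\'e of dimension $2n$, then its form extends uniquely to $\widehat F$, which is Poincar\'e of dimension $2n+1$. If $W\to F$ is an admissible Lagrangian with $\mathcal H^mp_*W=0$, then $\widehat W\to\widehat F$ is a Lagrangian.
\end{lemma}
\begin{proof}
We have $i^!\R_J=\R[-2m]$. For admissible $F$ and $F'$, the complex $i^*(\widehat F\otimes\widehat F')$ lies in degrees at most $2m-2$. So the fibre of the restriction
$$\Hom(\widehat F\otimes\widehat F',\R_J)\to\Hom(F^\circ\otimes F'^\circ,\R)$$
has cohomology only in degrees $\geq2$. Hence forms and their null-homotopies extend uniquely.

Along the ends, duality exchanges $i^*$ with $i^!$, and degree $d$ with degree $2m-d$. It therefore preserves the two conditions which characterize $\widehat F$. The map $\widehat F\to\widehat F^{\,\vee}$ is an isomorphism on the open part, so it is an isomorphism.

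If $\mathcal H^mp_*W=0$, then $i^!\widehat W$ lies in degrees $>m+1$. So the cone $\widehat F/\widehat W$ satisfies the same two conditions, and $\widehat F/\widehat W\to\widehat W^{\,\vee}$ is an isomorphism for the same reason.
\end{proof}

\begin{theorem}\label{main}
Let a group $G$ of odd order act freely by isometries on a homotopy sphere $\Sigma$ of odd dimension $n\geq5$, all of whose geodesics are closed. Let $Z=(S\Sigma\times S^3)/S^1$. Then for all $g\neq1$
$$\rho(g,Z)=\pm\,2\,\rho(g,\Sigma)^2+e,$$
where the sign depends only on $n$, and $e\in\{-1,0,1\}$.
\end{theorem}
\begin{proof}
Each $p_iE$ is a bundle with fibre $S^n$. So $F_0$ and $F_1$ are admissible, and
$$\widehat F_0=\widehat E_*\R_K,\qquad \widehat F_1=\R_J\oplus\R_J.$$
By the uniqueness in Lemma \ref{extension}, these identifications respect the forms. By Proposition \ref{cobordism}, $W$ is admissible and $p_*W$ has cohomology only in degrees $0$, $1$ and $n$. Since $1<m<n$, Lemma \ref{extension} shows that $\widehat W$ is a cobordism between $\widehat F_0$ and $\widehat F_1$. Lemma \ref{rho cobordism} gives
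$$\rho(g,K)=2\rho(g,J)\pm\Sign(g,\widehat W).$$

The map $p_*W\to p_*F_1$ is an isomorphism in degrees $\geq m$. So the fibre of $\widehat W\to\widehat F_1$ is $j_*\Phi^\circ$, and
$$H^{n+1}(J,j_*\Phi^\circ)=H^{n+1}(X,\Phi)=H^n(\Sigma)=\R.$$
Also $H^{n+1}(J,\widehat F_1)=0$. Hence $H^{n+1}(J,\widehat W)$ has dimension at most one, and $\Sign(g,\widehat W)\in\{-1,0,1\}$.

The orientation of $\overline\Gamma$ used here differs from the symplectic orientation of $T\Sigma$ by a sign depending only on $n$. The theorem now follows from Lemmas \ref{join} and \ref{K and Z}.
\end{proof}

\section{Applications}\label{section applications}

\subsection{A criterion for homeomorphism}
We use the following results of surgery theory, for groups of odd order and in dimension $2m-1\geq5$.
\begin{enumerate}
\item[(S1)] An oriented simple homotopy equivalence between fake lens spaces with equal $\rho$-invariants is homotopic to a homeomorphism \cite[Theorem 14E.7]{Wall}.
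\item[(S2)] The difference of $\rho$-invariants is additive on the topological structure group \cite{CM}. On the image of $L^s_{2m}(\Z G)$ it is given by the multisignature, which for cyclic $G$ is four times a virtual character \cite[Theorem 13A.4]{Wall}.
\item[(S3)] An element of $L^s_{2m}(\Z G)$ whose multisignature vanishes at all $g\neq1$ comes from $L_{2m}(\Z)$ \cite[\S10]{HT}.
\end{enumerate}

\begin{proposition}\label{criterion}
Let $u:M\to N$ be a simple homotopy equivalence of Besse manifolds of odd dimension $n\geq5$, with fundamental group $G$ of odd order. Let $\rho_M$ and $\rho_N$ be the $\rho$-invariants of the universal covers. Suppose that for each $g\neq1$ the number $2\rho_M(g)^2-2\rho_N(g)^2$ is an integer of absolute value less than $8$. Then $u$ is homotopic to a homeomorphism.
\end{proposition}
\begin{proof}
Orient $M$ so that $u$ has degree one. By Lemma \ref{parity} the integer in question lies in $8\OO$, so it is zero. Hence $\rho_M(g)=\pm\rho_N(g)$.

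Consider the covers with fundamental group $\langle g\rangle$. Their group of topological normal invariants is finite of odd order, so an odd multiple of the class of $u$ comes from the $L$-group. By (S2) we get $\rho_M(g)-\rho_N(g)\in4\OO$. By Lemma \ref{parity} we have $2\rho_N(g)\notin4\OO$. Therefore $\rho_M=\rho_N$.

The Sylow subgroups of $G$ are cyclic, because $G$ has odd order and acts freely on a sphere. By (S1) the normal invariant of $u$ vanishes on each Sylow cover, so it vanishes by transfer. Thus $u$ is obtained from the identity by the action of an element of $L^s_{2m}(\Z G)$. By (S3) this element comes from $L_{2m}(\Z)$, which acts trivially on the topological structure set.
\end{proof}

We shall also use Reidemeister torsion \cite{MilnorTorsion}. Let $C\subset G$ be cyclic, and let $\Delta_\zeta$ denote the absolute value of the torsion at a nontrivial character $\zeta$ of $C$. The bundle $Y/C\to\Sigma/C$ has a section, and its fibre is a sphere of even dimension. So the based chain complex of $Y/C$ is an extension of two copies of that of $\Sigma/C$, one of them shifted by $n-1$. This gives
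\begin{equation}\label{torsion}
\Delta_\zeta(Y/C)=\Delta_\zeta(\Sigma/C)^2.
\end{equation}

\subsection{Orbit equivalent geodesic flows}
An \emph{orbit equivalence} is a homeomorphism $SM\to SN$ which maps orbits of the geodesic flow to orbits. It need not be differentiable or preserve time.

\begin{theorem}\label{besse}
Let $N$ be a Besse manifold of odd dimension $n\geq5$ with fundamental group of odd order. Every closed Riemannian manifold $M$ whose geodesic flow is orbit equivalent to that of $N$ is homeomorphic to $N$.
\end{theorem}
\begin{proof}
The manifold $M$ is Besse of dimension $n$, with the same fundamental group $G$. After scaling, both universal covers are as in section \ref{section rho}. The equivalence lifts to a $G$-homeomorphism $h:Y_M\to Y_N$. Composing with $v\mapsto-v$ if necessary, we may assume that $h$ preserves the direction of the orbits.

Write $h(\phi_tv)=\phi_{\alpha(v,t)}h(v)$, where $\alpha$ is continuous and $\alpha(v,0)=0$. Then $\alpha(v,t)-t$ is $2\pi$-periodic in $t$. Its mean $\beta(v)$ satisfies $\beta(\phi_tv)=\beta(v)+t-\alpha(v,t)$. So $v\mapsto\phi_{\beta(v)}h(v)$ is a $G$-isomorphism of principal circle bundles. It preserves the Euler class, whose top power determines the orientation of $\GG$. Hence it induces an orientation preserving $G$-homeomorphism $Z_M\to Z_N$. By Theorem \ref{main}, the number $2\rho_M(g)^2-2\rho_N(g)^2$ is an integer of absolute value at most $2$.

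It remains to find a simple homotopy equivalence. Choose a unit vector field on $M$ and let $u$ be the composite $M\to SM\to SN\to N$. It is an isomorphism on $\pi_1$. It has degree $\pm1$, because $H_n(Y;\Z)\to H_n(\Sigma;\Z)$ is bijective. So $u$ is a homotopy equivalence.

By \eqref{torsion} and the topological invariance of torsion \cite{Chapman}, the covers of $M$ and $N$ with any given cyclic fundamental group $C$ have the same numbers $\Delta_\zeta$. So the torsion of $u$ restricts to zero in $\mathrm{Wh}(C)$. The group $\mathrm{Wh}(G)$ is rationally detected on cyclic subgroups, and it is torsion free because the Sylow subgroups of $G$ are cyclic \cite{Oliver}. Thus $u$ is simple, and Proposition \ref{criterion} applies.
\end{proof}

\begin{theorem}\label{space forms}
Let $N=S^n/G$ be a spherical space form with $n\geq2$. Every closed Riemannian manifold $M$ whose geodesic flow is orbit equivalent to that of $N$ is homeomorphic to $N$.
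\end{theorem}
\begin{proof}
For $n=2$ the order of $\pi_1(SM)$ determines $M$. Let $n\geq3$. Then $\pi_1M=G$, and the universal cover $\Sigma$ of $M$ is a homotopy sphere because $S\Sigma$ is $(n-2)$-connected. For trivial $G$ the claim is the topological Poincar\'e conjecture, which is known in all dimensions.

Suppose that $|G|>1$ is odd, so that $n$ is odd. For $n\geq5$ we apply Theorem \ref{besse}. For $n=3$ the group $G$ is cyclic, and $M$ is a lens space by geometrization. The last part of the previous proof gives a simple homotopy equivalence $M\to N$, and simple homotopy equivalent lens spaces are homeomorphic \cite[\S12]{MilnorTorsion}.

Suppose that $|G|$ is even. Then $G$ contains the antipodal map $z$, and we reduce to a wiedersehen metric as in \cite{LS}. The orbits in $S\Sigma$ form a locally trivial circle bundle, so their lengths vary continuously. They have a common period by Wadsley's theorem \cite[Appendix A]{Besse}, so they all have the same length, say $2\pi$. The involution $z$ preserves every orbit, and hence translates it by $\pi$. The minimum of $d(x,zx)$ is realized along a geodesic which $z$ translates by that distance. Therefore $d(x,zx)=\pi$ for all $x$, and every geodesic from $x$ minimizes until it reaches $zx$. By the theorem of Berger, Kazdan, Weinstein and Yang \cite[Appendices D, E]{Besse}, \cite{Yang}, the metric on $\Sigma$ is round.

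Finally, let $g\in G\setminus\{1,z\}$. On a round sphere, the oriented geodesics which $g$ translates by $\theta$ form a copy of $\mathbb{CP}^{d-1}$, where $d$ is the multiplicity of the eigenvalue $e^{i\theta}$. Rotation numbers are topological invariants. So the two representations of $G$ have the same character, and $M$ is isometric to $N$ up to scaling.
\end{proof}

\subsection{Fake lens spaces}
Here we make no assumption on the conjugacy class of the flow. Let $p$ be an odd prime and $m\geq3$. Let $L=L(p;a_1,\dots,a_m)$ be the lens space for which a generator $g$ acts on $\mathbb C^m$ with eigenvalues $e^{2\pi ia_j/p}$, and put $A=\{\pm a_1,\dots,\pm a_m\}\subset\Z/p$. We call $L$ \emph{generic} if $A$ has $2m$ elements and
$$b+b'\neq2a\qquad\text{for all }a\in A\text{ and }b,b'\in A\setminus\{\pm a\}.$$
An example is $L(17;1,2,6)$. For fixed $m$, the proportion of generic weights tends to $1$ as $p\to\infty$.

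\begin{theorem}\label{lens}
A Besse manifold which is simple homotopy equivalent to a generic lens space is homeomorphic to it.
\end{theorem}

Let $M=\Sigma/G$ be such a manifold. For $a\in\Z/p$ nonzero, let $\GG_a\subset\GG$ be the set of geodesics with $g\gamma(t)=\gamma(t+2\pi a/p)$. The fixed set $\GG^G$ is the disjoint union of the $\GG_a$, and reversal identifies $\GG_a$ with $\GG_{-a}$. We first determine these sets and their normal representations.

\begin{lemma}
The set $\GG_a$ is a point for $a\in A$, and is empty otherwise.
\end{lemma}
\begin{proof}
By \eqref{cohomology G} and the Lefschetz formula, $\chi(\GG^G)=2m$. By Smith theory the total mod $p$ Betti number of $\GG^G$ is at most $2m$. Hence $\chi(\GG_a)=\dim H^*(\GG_a;\Z/p)$ for every $a$.

We compute the torsion of $Y/G$ at the character $g\mapsto\zeta$. The part over $\GG_a$ is a circle bundle whose fibre represents $g^{1/a}$. It contributes $|1-\zeta^{1/a}|^{\chi(\GG_a)}$. The remaining relative chain complex is an extension of the twisted complex of $(\GG,\GG^G)$ and its shift by one. These are acyclic, because $G$ acts trivially on the homology of the pair, and their torsions cancel. By \eqref{torsion} and the hypothesis,
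$$\prod_a|1-\zeta^{1/a}|^{\chi(\GG_a)}=\Delta_\zeta(L)^2=\prod_{a\in A}|1-\zeta^{1/a}|$$
for all $\zeta\neq1$. The Franz independence lemma \cite[\S12]{MilnorTorsion} gives $\chi(\GG_a)=1$ for $a\in A$, and $\chi(\GG_a)=0$ otherwise. The components of $\GG_a$ are closed symplectic manifolds, hence orientable, and the lemma follows.
\end{proof}

For $a\in A$, the geodesic in $\GG_a$ projects to a closed geodesic $c_a$ of length $2\pi/p$ in $M$. Its Poincar\'e map has order $p$ and no eigenvalue $1$. So it is symplectically conjugate to a product of plane rotations by angles $2\pi w/p$, where $w$ runs through a multiset $\mathcal W_a$ of $n-1$ nonzero residues. For the round metric on $L$ this multiset is
$$\mathcal W_a^0=\{1-b/a:\ b\in A\setminus\{\pm a\}\}.$$
Genericity says that $\mathcal W^0_a$ contains no pair of opposite residues.

\begin{lemma}\label{weights}
We have $\mathcal W_a=\mathcal W_a^0$ for all $a\in A$.
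\end{lemma}
\begin{proof}
By Lemma \ref{index}, $c_a$ has mean index $2(n-1)/p$. For $j$ prime to $p$, Bott's iteration formula \cite[Theorem 8.3.1]{Long} reads
\begin{equation}\label{bott}
\ind(c_a^j)=\frac{2(n-1)j}{p}+\sum_{w\in\mathcal W_a}\Big(1-2\Big\{\frac{jw}{p}\Big\}\Big),
\end{equation}
where braces denote the fractional part. We claim that these indices depend only on $A$.

Fix $\nu\neq0$ in $\Z/p$. Following Grove \cite{Grove}, consider the energy on the twisted loop space
$$\LL_\nu=\{\gamma:\R\to\Sigma\mid\gamma(t+1)=g^\nu\gamma(t)\}.$$
The circle $\R/p\Z$ acts on it with finite stabilizers. The critical circles are the lifts of the $c_a^j$ with $j\equiv\nu a$, and they are nondegenerate. Exactly $2m$ of them are shorter than $2\pi$, and these have distinct lengths. By \eqref{bott}, the longer ones have index at least $2(n-1)=4m-4$. The short ones come in pairs $c_a^j$, $c_{-a}^{p-j}$, whose lengths add up to $2\pi$ and whose indices add up to $4m-4$.

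Viewing a twisted loop as a loop of period $p$ gives an equivariant map $\LL_\nu\to\LL\Sigma$ over $\Sigma$. On the fibres it multiplies $\pi_{n-1}$ by $p$, so it is a rational equivalence. Since $\LL\Sigma$ has fixed points, all powers of the equivariant Euler class of $\LL_\nu$ are nonzero. Lusternik--Schnirelmann theory then gives critical circles of indices $0,2,\dots,2m$ with strictly increasing lengths. They are short, because $2m<4m-4$.

The first $m$ of these circles, together with their partners, exhaust the short circles. So the circle of index $2m$ is the partner of the one of index $2m-4$, and both circles of index $2m-2$ lie between these two in length. Thus, in order of length, the short circles have indices
$$0,\ 2,\ \dots,\ 2m-2,\ 2m-2,\ 2m,\ \dots,\ 4m-4.$$
This proves the claim, which applies to the round metric as well.

Let $\mu(w)$ be the multiplicity of $w$ in $\mathcal W_a$ minus its multiplicity in $\mathcal W^0_a$. By \eqref{bott} we have $\sum_w\mu(w)(\{jw/p\}-\frac12)=0$ for all $j$ prime to $p$. The generalized Bernoulli number $B_{1,\psi}$ is nonzero for every odd Dirichlet character $\psi$ modulo $p$. So Fourier analysis on $(\Z/p)^\times$ gives $\mu(w)=\mu(-w)$. By genericity one of $\pm w$ is absent from $\mathcal W^0_a$, whence $\mu\geq0$. As $\sum_w\mu(w)=0$, we get $\mu=0$.
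\end{proof}

\begin{proof}[Proof of Theorem \ref{lens}]
The group $G$ acts on $B=(Y\times D^4)/S^1$ with one fixed point for each $a\in A$. The oriented tangent representation at that point is determined by $a$ and $\mathcal W_a$. By the $G$-signature theorem \cite[\S7]{AS}, $\rho(g^\nu,Z)$ equals $\Sign(g^\nu,B)$ minus a sum of terms which depend only on these representations. By Lemma \ref{weights} this sum is the same for $M$ and for $L$. By \eqref{cohomology G} we have $\Sign(g^\nu,B)\in\{-1,0,1\}$.

Theorem \ref{main} now shows that $2\rho_M(g^\nu)^2-2\rho_L(g^\nu)^2$ is an integer of absolute value at most $4$. We conclude by Proposition \ref{criterion}.
\end{proof}

Without genericity, the indices do not detect pairs of opposite residues in $\mathcal W_a$, and the sets $\GG_a$ may have positive dimension. Theorem \ref{main} still holds in that case, but we have not determined its left hand side.

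\section{Appendix: Poincar\'e complexes of sheaves}

Let $V$ be a compact subanalytic set with a subanalytic $G$-action and a commuting subanalytic involution $\iota$. The involution is the identity unless one is specified. A \emph{complex} on $V$ is a bounded $G$-equivariant constructible complex of sheaves of real vector spaces \cite[Ch.~VIII]{KS}. All functors are derived, and fibres and cones are taken in the dg enhancement. We write $\omega_V$ for the dualizing complex, and $\R_B$ for the constant sheaf on a locally closed set $B$, extended by zero.

A \emph{form of dimension $d$} on $F$ is a map $F\otimes\iota^*F\to\omega_V[-d]$ which is invariant under transposition. Since $2$ is invertible, no higher symmetry data are needed. Put $F^\vee=\mathcal Hom(\iota^*F,\omega_V[-d])$. The form is \emph{Poincar\'e} if $F\to F^\vee$ is an isomorphism. An example is the constant sheaf on a closed oriented $d$-manifold.

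A \emph{Lagrangian} is a map $W\to F$, together with a null-homotopy of the induced form on $W$, such that $W\to F\to W^\vee$ is a fibre sequence. A \emph{cobordism} between $F_0$ and $F_1$ is a Lagrangian in $F_0\oplus-F_1$. We use three standard operations; see \cite[\S1]{Ranicki}, and \cite{Calmes} for stable categories with duality.
\begin{enumerate}
\item[(A1)] Direct image under an $\iota$-invariant subanalytic $G$-map preserves Poincar\'e complexes and cobordisms. Cobordisms are composed by fibre product.
\item[(A2)] For any form on $F$, the cone $\partial F$ of $F\to F^\vee$ is Poincar\'e of dimension $d-1$. An isometry $\partial F\cong-\partial F'$ gives a Poincar\'e complex $F\cup F'$ and a fibre sequence $F\to F\cup F'\to F'^\vee$. The form on $F\cup F'$ restricts to the given forms on $F$ and $F'$.
\item[(A3)] Let $F$ be Poincar\'e, and let $D\to F$ be a map with a null-homotopy of the induced form. The result of \emph{surgery} on $D$ is the Poincar\'e complex $\fib(F/D\to D^\vee)$. The \emph{trace} $\fib(F\to D^\vee)$ is a cobordism between $F$ and this complex.
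\end{enumerate}

\begin{lemma}\label{hypersurface}
Let $F$ be a Poincar\'e complex of dimension $d$ on an oriented $d$-manifold, concentrated in degree zero. Suppose that $F$ is locally constant on a two-sided hypersurface $S$ and on its complement, and that the form is definite on the stalks away from $S$. Then $F$ is locally constant.
\end{lemma}
\begin{proof}
Let $F_x$ be a stalk on $S$, and $F_\pm$ the nearby stalks on the two sides. By self-duality the complex of sections supported on $S$ has stalk $F_x^*[-1]$. This gives an exact sequence
$$0\to F_x\to F_+\oplus F_-\to F_x^*\to0.$$
The form is a map of sheaves, so the two images of an element of $F_x$ have the same square. By definiteness, if one image vanishes then so does the other. Hence both maps $F_x\to F_\pm$ are injective, and by counting dimensions they are bijective.
\end{proof}

Let $W$ be a cobordism between Poincar\'e complexes of dimension $2l-1$. Its global sections form an algebraic Poincar\'e pair over $\R[G]$. The intersection form of this pair is nondegenerate on the image of relative cohomology in $H^l(V,W)$, and we write $\Sign(g,W)$ for its $G$-signature.

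\begin{lemma}\label{rho cobordism}
Let $G$ act freely on $V$. Let $N_0$ and $N_1$ be closed oriented free $G$-manifolds of dimension $2l-1$, some multiples of which bound compact oriented subanalytic free $G$-manifolds. Let $u_i:N_i\to V$ be subanalytic $G$-maps. If $W$ is a cobordism between $u_{0*}\R_{N_0}$ and $u_{1*}\R_{N_1}$, then
$$\rho(g,N_1)-\rho(g,N_0)=\pm\Sign(g,W)\qquad\text{for }g\neq1.$$
\end{lemma}
\begin{proof}
We first show that an even dimensional Poincar\'e complex $F$ on a compact free $G$-space has $\Sign(g,F)=0$ for $g\neq1$. It descends to the quotient, where it is constructible for some triangulation. By Woolf's theorem \cite{Woolf}, the Witt groups of constructible complexes form a homology theory on compact polyhedra. For real sheaves its coefficients are $\Z$ in degrees divisible by four and zero otherwise. The $G$-signature is a homomorphism on the value of this theory on $BG$. Rationally that value comes from a point, and the classes from a point give multiples of the regular representation.

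Now let $kN_i=\partial B_i$. Map $V$ equivariantly to a highly connected compact free $G$-manifold, and extend the composites with $u_i$ subanalytically over the $B_i$. The direct images of $\R_{B_0}$, of $k$ copies of $W$ and of $\R_{B_1}$ glue to a Poincar\'e complex of dimension $2l$. Its $G$-signature vanishes at $g$, and the lemma follows from Novikov additivity.
\end{proof}

\end{document}
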